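\documentclass[10pt]{article}
\usepackage{amsmath}
\usepackage{theorem}
\theorembodyfont{\rmfamily}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Z}{\mathbf{Z}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\startproof}{\noindent\emph{Proof.} }
\providecommand{\qed}{\hfill\rule{1.5ex}{1.5ex}}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{theorem}[lemma]{Theorem}

\title{Improvement of stabilizer based entanglement distillation
protocols by masked parity checks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
This paper gives a method by which a stabilizer based entanglement
distillation protocol (EDP) can detect an error without identifying its
type. The method uses dephased Bell pairs as masks. With enough such
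pairs, every entangled two-qubit Bell diagonal state can be distilled at
a rate arbitrarily close to the Rains bound. Together with a recent
converse, this shows that two-way distillable entanglement is strictly
superadditive on two-qubit states. Masks can also be extracted from
Werner states, so the method improves known EDPs without any extra
resource. For fidelity $1-\eps$, we construct an EDP that exceeds the
hashing yield by at least $(7/9-o(1))\eps$, and we prove that the best
previous EDPs exceed it by at most $(2/3+o(1))\eps$.
\end{abstract}

\section{Introduction}

An entanglement distillation protocol (EDP) turns noisy entangled pairs
into nearly perfect ones by local operations and classical communication
(LOCC) \cite{bbpssw,bdsw}. Its yield is the number of perfect pairs
obtained per input. The best yield $D$ with two-way communication is
unknown even for the two-qubit Werner state, for which it equals the
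two-way capacity of the depolarizing channel.

Every stabilizer code gives an EDP \cite{matsumoto,dehaene}. Watanabe,
Matsumoto and Uyematsu \cite{wmu} classified the encoding operators of
these EDPs, and found by search an EDP from a $[[4,2]]$ code that improves
on the QPA protocol \cite{qpa}. The search was later extended to longer
codes \cite{jansen,goodenough}. Higher yields come from adaptive EDPs that
combine stabilizer measurements with partial breeding \cite{vv}. The best
ones known to us are the bisection protocol of Hostens, Dehaene and De Moor
\cite{hostens} and the lookahead protocols of Barber and Pirandola
\cite{lookahead}, preceded at low fidelity by recurrence steps (see also
\cite{abdelhadi}).

For a Werner state of fidelity $F=1-\eps$, write the yield of an EDP as
\begin{equation}\label{eq-gain}
1-h(\eps)-\eps\log 3+G ,
\end{equation}
where $h$ is the binary entropy and logarithms are to base 2. Hashing has
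$G=0$, the protocol of \cite{vv} has $G\approx\eps/3$, and that of
\cite{hostens} reaches $G\approx 2\eps/3$. The Rains bound $1-h(F)$
\cite{vp,rains} says that $G\le\eps\log3$. The term $\eps\log 3$ is the
price of learning whether each error is $X$, $Y$ or $Z$. This price is hard
to avoid, because a parity check on a pair reacts to only two of the three
errors.

In this paper, we check the parity of the data together with that of a
\emph{mask}, which consists of pairs with phase errors only. Further checks
on the mask then evaluate nonlinear functions of the data. Afterwards a
suitable encoding operator turns the mask into perfect pairs, so that none
of its distillable entanglement is lost. Evaluating a nonlinear function on
masked data is an idea from secure computation \cite{beaver,ishai}. We
obtain three results.
\begin{enumerate}
\item When enough dephased pairs are distilled alongside it, every
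entangled two-qubit Bell diagonal state contributes its Rains bound, up to
an arbitrarily small loss (Theorem~\ref{th-rains}). This is optimal among
all LOCC protocols. Barber and Pirandola \cite{gap}, refining a method of
Lami \cite{lami}, proved that a state of full rank does not reach this
bound alone. Hence $D$ and the two-way quantum capacity are strictly
superadditive (Corollary~\ref{cor-super}). Shor, Smolin and Terhal
\cite{sst} derived nonadditivity of $D$ from a conjecture on bound
entanglement. We know of no earlier violation by two-qubit states or by
Pauli channels.
\item For Werner states alone and every $1/2<F<1$, each finite protocol of
the kinds in \cite{wmu,vv,hostens,lookahead} is strictly improved by masks
(Theorem~\ref{th-every}). We do not evaluate the size of this improvement.
\item For Werner states alone, an explicit EDP has $G\ge(7/9-o(1))\eps$ as
$\eps\to0$, and $G\ge0.68\eps$ for all $\eps\le10^{-4}$
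(Theorem~\ref{th-79}). Two classes that contain the earlier EDPs cannot
pass the coefficient $2/3$ (Theorem~\ref{th-23}).
\end{enumerate}

The paper has the following structure. Section~\ref{sec-pre} fixes the
class of protocols and recalls known bounds. Section~\ref{sec-mask}
constructs masked checks and proves the first result.
Section~\ref{sec-good} applies them to Werner states.

\section{Preliminary}\label{sec-pre}

In this section, we recall the operations from which stabilizer based EDPs
are built, a way to compute their yields, and the bounds on $D$ that we
use. All systems are qubits.

\subsection{Bell states}

For $v=(x|z)\in\Z^{2m}$, let $\ket{\beta^m(v)}$ be the state obtained from
$m$ perfect pairs $(\ket{00}+\ket{11})/\sqrt2$ by applying
$X^{x_1}Z^{z_1}\otimes\cdots\otimes X^{x_m}Z^{z_m}$ on Bob's side. We call
$v$ the \emph{label}, and we name labels by the corresponding Pauli
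operators. The symplectic inner product is
$\langle(x|z),(x'|z')\rangle=z\cdot x'+x\cdot z'$.

A \emph{block} is a set of $m$ pairs in a state
$\sum_vP(v)\ket{\beta^m(v)}\bra{\beta^m(v)}$ with $P$ known. Its
\emph{value} is $\Phi=m-H(v)$, where $H$ is the Shannon entropy. A single
pair has fidelity $F=P(0)$. The Werner state $W_F$ gives probability
$\eps/3$ to each of $X,Y,Z$. The dephased pair $\sigma_q$ has label $Z$
with probability $q$, and label $0$ otherwise.

\subsection{Stabilizer based EDP}

We use the asymptotic framework of \cite{vv,hostens}. A \emph{pool} is a
large number of independent copies of a block. A \emph{protocol} consists
of finitely many of the following steps. Each step acts on a fixed fraction
of a pool, and the blocks are then sorted into new pools by their outcomes.
\begin{description}
\item[Rotation.] The label becomes $Mv+t$, where $M$ is symplectic. Alice
and Bob apply $\overline U$ and $U$ for a Clifford operator $U$, and Bob
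applies a Pauli operator \cite{dehaene}.
\item[Measurement of $\xi\ne0$.] This is the EDP whose stabilizer has the
single generator $\xi$. It reveals $\langle\xi,v\rangle$ and destroys one
pair. After measurements of mutually orthogonal vectors spanning $C$, there
remain $m-\dim C$ pairs. Given the outcomes, their label is a one-to-one
function of $v+C$ \cite{wmu,hostens}.
\item[Reading.] A linear function $y$ of the label of each block is
revealed, and the block is not disturbed. Asymptotically this consumes
$H(y)$ perfect pairs per block and has vanishing error. This is the
partial breeding of \cite{vv}.
\item[Regrouping.] Blocks are merged, or a block with a product
distribution is split.
\item[Discarding.] A block is thrown away.
\item[Forgetting.] A new pool is formed by drawing each of its blocks from
a randomly chosen pool $S$, and $S$ is not used again.
\end{description}
At the end, every remaining block is \emph{hashed}: its whole label is read
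and rotated to $0$. The yield is the number of perfect pairs produced,
minus the number consumed, per input.

The pairs needed for reading are borrowed. This does not change the
achievable rate when the input has $D>0$, as all our inputs do. One distills
enough pairs for one batch, and then reuses the returned pairs over many
batches.

\begin{definition}
The \emph{gain} of a step is the expected increase of the total value of
the blocks, minus the number of perfect pairs consumed.
\end{definition}

\begin{lemma}\label{lem-gain}
The yield is the value of the input plus the total gain per input.
Rotation, reading and regrouping have gain $0$. Discarding has gain $-\Phi$,
and forgetting has gain $-I(S;v)$. A sequence of $r$ measurements, chosen
adaptively, with outcomes $T$ and span $C$, has gain
\begin{equation}\label{eq-meas}
H(T)-r+H(v\mid v+C,T).
\end{equation}
\end{lemma}
\startproof Reading $y$ lowers the expected entropy by $H(y)$, which equals
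its cost. In particular, hashing a block returns its value, and the first
claim follows by summing over the steps. The measurements change the value
by $-r+H(v)-H(v+C\mid T)$, which is (\ref{eq-meas}) by the chain rule. The
other cases are immediate. \qed

\medskip
Thus $G$ in Eq.~(\ref{eq-gain}) is the total gain per Werner pair.

\subsection{Bounds on distillable entanglement}

By definition, $D(\rho\otimes\sigma)\ge D(\rho)+D(\sigma)$ and
$D(\rho^{\otimes N})=ND(\rho)$. A Bell diagonal pair with $F>1/2$ has
positive yield under recurrence followed by hashing \cite{bbpssw,bdsw}. The
two-way quantum capacity $Q_2$ of a Pauli channel equals $D$ of its Choi
state \cite{bdsw}.

The relative entropy of entanglement $E_R$ is convex and subadditive, is at
most $m$ on $m$ pairs, and bounds $D$ from above \cite{vp,rains}. By
subadditivity, it also bounds yields obtained with borrowed pairs. For a
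Bell diagonal pair with $F\ge1/2$, both $E_R$ and the Rains bound equal
$1-h(F)$. In particular $D(\sigma_q)=1-h(q)$.

\begin{theorem}[{\cite[Theorem 1(b)]{gap}}]\label{th-gap}
If a Bell diagonal pair $\rho$ has $F>1/2$ and all four labels have positive
probability, then $D(\rho)<1-h(F)$.
\end{theorem}

The statement in \cite{gap} holds even for PPT operations. We use it only in
Corollary~\ref{cor-super} and Theorem~\ref{th-every}.

\section{Construction of masked parity checks}\label{sec-mask}

In this section, we show how a mask is removed from the data
(Lemma~\ref{lem-erase}), how it tests for the presence of an error
(Lemma~\ref{lem-test}), and how it is made from dephased pairs
(Lemma~\ref{lem-prep}). Then we attain the Rains bound
(Theorem~\ref{th-rains}) and deduce superadditivity
(Corollary~\ref{cor-super}).

\subsection{Construction method}

\begin{definition}
A \emph{mask} with distribution $\mu$ on $\Z^k$ is a block of $k$ pairs with
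label $(0|u)$, where $u$ has distribution $\mu$.
\end{definition}

\begin{lemma}\label{lem-erase}
Suppose that a block consists of data pairs with label $v$ and other pairs
with label $(0|u)$, and that $u$ is a known affine function of $v$ on the
support of the distribution. Then a rotation makes the latter pairs perfect
and leaves $v$ unchanged.
\end{lemma}
\startproof Let $(x|z)$ be the label of one of the latter pairs, and let
$z=\langle\xi,v\rangle+c$ on the support. Consider
\[
(v;\,x,z)\mapsto(v+x\xi;\;x,\;z+\langle\xi,v\rangle).
\]
In the inner product of two images, each of the new terms
$x\langle\xi,v'\rangle$ and $x'\langle\xi,v\rangle$ occurs twice. Hence the
map is symplectic. Since $x=0$, it fixes $v$ and replaces $z$ by $c$, which a
translation removes. Repeat this for each pair. \qed

\medskip
For $d=(d_1,d_2)\in\Z^2$, let $b(d)=d_1+d_2+d_1d_2$. This is $1$ exactly
when $d\neq0$, and
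\begin{equation}\label{eq-quad}
b(u+t)=b(u)+b(t)+\langle u,t\rangle .
\end{equation}

\begin{definition}
For $0<\theta<1$, let $\mu_\theta$ be the distribution of
$(u,w)\in\Z^2\times\Z$, where $u$ is uniform, $w=b(u)+\zeta$, and $\zeta$ is
an independent bit with $\Pr(\zeta=1)=\theta/(1+\theta)$.
\end{definition}

\begin{lemma}\label{lem-test}
Given a data pair with label $d$ and a mask with distribution $\mu_\theta$,
Alice and Bob can, with gain $0$, obtain $y=b(d)+\zeta$ and make the mask
perfect. The data pair is left with the distribution of $d$ conditioned on
$y$.
\end{lemma}
\startproof They first read $t=u+d$. It is uniform and independent of
$(d,\zeta)$. Knowing $t$, they read the linear function
$w+\langle u,t\rangle$ and add $b(t)$. By Eq.~(\ref{eq-quad}), the result is
$b(u+t)+\zeta=y$. Given $t$ and $y$, we have
\[
u=d+t,\qquad w=y+b(t)+\langle d,t\rangle .
\]
Both are affine in $d$, so Lemma~\ref{lem-erase} applies. Only readings and
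rotations have been used. \qed

\begin{lemma}\label{lem-prep}
Let $0<q<1/2$ and $\delta>0$, and let $\mu$ be a strictly positive
distribution on $\Z^k$. Masks with distribution $\mu$ can be made from a
finite number of copies of $\sigma_q$ per mask, with gain at least $-\delta$
per mask. The other blocks produced in the process are hashed.
\end{lemma}
\startproof Fix $M$ and put $K=kM$. For a nonempty $S\subset\Z^K$ and an
integer $J$, let $A(u)$ be the vector that lists the bits $a\cdot(u+s)$ for
all $a\in\Z^K$ and $s\in S$, each repeated $J$ times. The map $A$ is affine
and injective. For fixed $s$, half of the bits $a\cdot(u+s)$ are $1$, unless
$u=s$, in which case none is. So $A(u)$ has Hamming weight
\[
J\,2^{K-1}\,(|S|-\mathbf 1_S(u)).
\]

Take one copy of $\sigma_q$ for each coordinate of $A$. Read the $z$ part of
the label modulo the image of the linear part of $A$. With positive
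probability, the coset obtained is the image of $A$. Every invertible linear
map of $z$ extends to a symplectic map that preserves $x=0$. Hence a rotation
takes $(0|A(u))$ to $(0|u)$ on $K$ pairs and makes the other pairs perfect.
The distribution $P_S$ of $u$ is proportional to $1$ on $S$ and to
$(q/(1-q))^{J2^{K-1}}$ outside $S$. As $J\to\infty$, it tends to the uniform
distribution $U_S$ on $S$. So far the gain is $0$.

Now let $S$ range over the type classes of $(\Z^k)^M$, of which there are at
most $(M+1)^{2^k}$. The $U_S$ form a basis of the permutation invariant
functions on $(\Z^k)^M$, and $\mu^{\otimes M}$ has strictly positive
coefficients in this basis. The $P_S$ are also permutation invariant.
Therefore, for large $J$, they form a basis too, and
$\mu^{\otimes M}=\sum_Sc_SP_S$ with all $c_S>0$. Choose $S$ with probability
$c_S$, take a mask with distribution $P_S$, forget $S$, and split the result
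into $M$ masks. The gain per mask is at least $-2^k\log(M+1)/M$, which
exceeds $-\delta$ for large $M$. \qed

\subsection{Attainment of the Rains bound}

\begin{theorem}\label{th-rains}
Let $\rho$ be a Bell diagonal pair with $1/2<F<1$, and let $0<q<1/2$. For
every $\delta>0$, there are an integer $N$ and a protocol for
$\rho\otimes\sigma_q^{\otimes N}$ with yield at least
$1-h(F)+N(1-h(q))-\delta$. Consequently,
\[
\lim_{N\to\infty}\bigl[D(\rho\otimes\sigma_q^{\otimes N})-ND(\sigma_q)\bigr]
=1-h(F).
\]
\end{theorem}
\startproof Let $d$ be the label of $\rho$, let $\eps=1-F$, and let
$H_1=H(d\mid d\ne0)\le\log3$. The value of $\rho$ is $1-h(F)-\eps H_1$.

Suppose that a pair currently has odds $\Pr(d\neq0)/\Pr(d=0)=\theta<1$.
Apply Lemma~\ref{lem-test} with the mask $\mu_\theta$. By Bayes' rule, the
odds become $\theta^2$ if $y=0$ and $1$ if $y=1$. The distribution of $d$
given $d\ne0$ does not change. If $y=1$, the pair has value
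$1-(1+H_1/2)=-H_1/2$, and we discard it, with gain $H_1/2$. If $y=0$, we
test it again. We start from $\theta=\eps/F$, and we hash the pairs that
survive $J$ tests.

A pair with $d\neq0$ survives a test only if $\zeta=1$, which has probability
less than $1/2$. Hence the probability that $d\ne0$ and the pair is discarded
is at least $\eps-2^{-J}$. Exactly half of the discarded pairs have $d\ne0$.
So discarding gains at least $(\eps-2^{-J})H_1$ per input. Choose $J$ with
$2^{-J}\log3\le\delta/2$. At most $J$ masks per input are needed, and we make
each by Lemma~\ref{lem-prep} with gain at least $-\delta/(2J)$. This takes a
finite number $N$ of copies of $\sigma_q$ per input. Lemma~\ref{lem-gain} now
gives the stated yield.

The expression in brackets is nondecreasing in $N$. It is at most $1-h(F)$ by
the subadditivity of $E_R$. This proves the limit. \qed

\begin{corollary}\label{cor-super}
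For every $\rho$ as in Theorem~\ref{th-gap} and every $0<q<1/2$,
\[
D(\rho\otimes\sigma_q)>D(\rho)+D(\sigma_q).
\]
In particular, $Q_2$ is strictly superadditive for a qubit depolarizing
channel with error probability $0<\eps<1/2$ and a dephasing channel with error
probability $q$.
\end{corollary}
\startproof By Theorems~\ref{th-gap} and \ref{th-rains}, there is an $N$ with
$D(\rho\otimes\sigma_q^{\otimes N})>D(\rho)+ND(\sigma_q)$. Then
\[
ND(\rho\otimes\sigma_q)=D(\rho^{\otimes N}\otimes\sigma_q^{\otimes N})
\ge D(\rho\otimes\sigma_q^{\otimes N})+(N-1)D(\rho)>ND(\rho)+ND(\sigma_q).
\]
The two channels and their product are Pauli channels. \qed

\section{EDP with good performance}\label{sec-good}

In this section, the input consists of Werner pairs only, and the protocol
must supply its own masks. We first improve known EDPs at every fidelity
(Theorem~\ref{th-every}). Then we construct an explicit EDP for high fidelity
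(Lemmas~\ref{lem-bisect} and \ref{lem-session}, Theorem~\ref{th-79}) and
compare it with the known ones (Theorem~\ref{th-23}).

\subsection{Improvement at every fidelity}

\begin{theorem}\label{th-every}
Let $1/2<F<1$, and let $\Pi$ be a protocol for $W_F$ that satisfies one of the
following conditions.
\begin{enumerate}
\item[(a)] $\Pi$ hashes, at a positive rate, a block in which two labels have
different nonzero probabilities.
\item[(b)] $\Pi$ treats all blocks with the same history of outcomes alike,
merges only blocks with the same history, and neither splits nor forgets.
\end{enumerate}
Then another protocol for $W_F$ has a strictly larger yield.
\end{theorem}
\startproof Let $Y$ be the yield of $\Pi$, and let $R=1-h(F)$. We have $Y<R$
by Theorem~\ref{th-gap}.

(a) Let $P(v_0)>P(v_1)>0$. Before hashing the block, read its label modulo
$v_0+v_1$. If only $v_0$ and $v_1$ remain possible, a rotation turns the block
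into perfect pairs and one $\sigma_q$ with $0<q<1/2$. So $\Pi$ can deliver
$c>0$ copies of $\sigma_q$ per input, together with $Y-c(1-h(q))$ perfect
pairs. Take $N$ from Theorem~\ref{th-rains} with $\delta=(R-Y)/2$, and distill
these copies with $c/N$ further Werner pairs. The overall yield is at least
\[
\frac{Y+(c/N)(R-\delta)}{1+c/N}>Y .
\]

(b) Regard discarding as a series of measurements, and reading and hashing as
series of one-bit readings. Follow the history produced when all input labels
are $0$. We may assume that such an input keeps the label $0$. Consider the
step at which the label becomes known, and let $\langle\xi,\cdot\rangle$ be
the function that it reveals. The support of the label just before this step
is a subspace $V\neq\{0\}$. We have $V\cap\xi^\perp=\{0\}$ if the step is a
reading, and $V\cap\xi^\perp\subset\{0,\xi\}$ if it is a measurement. So either
$\dim V=1$, or the step is a measurement and $V$ is spanned by $\xi$ and a
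vector $\eta$ with $\langle\xi,\eta\rangle=1$. In both cases, a rotation turns
the block into perfect pairs and one noisy pair.

We claim that the noisy pair has fidelity greater than $1/2$. The Werner pairs
from which the block descends can be generated as follows. Choose an axis $X$,
$Y$ or $Z$ uniformly for each pair, and apply that error if $u_i=1$, where the
$u_i$ are independent bits with $\Pr(u_i=1)=\eps$. Fix the axes. The vectors
$u$ that produce our history form a subspace $\Lambda$. The corresponding
errors commute, so their image in $V$ has at most two elements. Hence there is
a vector $g$ such that, for $u\in\Lambda$, the current label is $0$ exactly
when $g\cdot u=0$. Now
\[
\mathrm E\bigl[\mathbf 1_\Lambda(u)(-1)^{g\cdot u}\bigr]
=\frac1{|\Lambda'|}\sum_{a\in\Lambda'}(1-2\eps)^{\mathrm{wt}(a+g)}>0 ,
\]
where $\Lambda'$ is the dual of $\Lambda$ for the dot product and
$\mathrm{wt}$ is the Hamming weight. Averaging over the axes proves the claim.

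If $\dim V=1$, the noisy pair is $\sigma_q$ with $0<q<1/2$. Hashing it is at
least as good as the step taken by $\Pi$, so (a) applies. Otherwise the step
destroys a pair, and $\Pi$ gets no more from the block than its perfect pairs.
Distilling the noisy pair instead is strictly better. \qed

\begin{remark}
The EDP of \cite{wmu} satisfies (a) whenever its yield is positive, because the
blocks that it hashes have full support and cannot all be uniform. The
protocols of \cite{vv,hostens} satisfy (a), because they hash unmeasured blocks
with zero $X$ parity. Every lookahead protocol \cite{lookahead} that terminates
satisfies (b), also when it is preceded by the recurrence steps of \cite{qpa}.
\end{remark}

\subsection{Explicit protocol for high fidelity}

For a block of $m$ Werner pairs, let $d\in\Z^2$ be the sum of the labels of its
pairs. For $c\neq0$ we have $\mathrm E(-1)^{\langle c,d\rangle}=(1-4\eps/3)^m$.
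So each nonzero value of $d$ has the same probability $s(m)$, where
\begin{equation}\label{eq-s}
s(m)=\frac{1-(1-4\eps/3)^m}{4},\qquad
m\eps\Bigl(1-\frac{2m\eps}3\Bigr)\le 3s(m)\le m\eps .
\end{equation}

\begin{definition}
An \emph{odd block} is a block of $m=2^r$ Werner pairs conditioned on
$\langle c,d\rangle=1$, for a known $c\neq0$.
\end{definition}

Equivalently, $d$ is conditioned to lie in a known set of two nonzero values.
The next lemma is the bisection idea of \cite{hostens}.

\begin{lemma}\label{lem-bisect}
An odd block can be processed with gain at least $1-1/m$.
\end{lemma}
\startproof After the same rotation of every pair, the condition is
$\sum_ix_i=1$. For an interval $I$ of positions, let $Z_I$ be the vector with
$Z$ on $I$. Start with $I=\{1,\ldots,m\}$. Measure $Z_{I'}$ for the left half
$I'$ of $I$, and replace $I$ by the half on which $\sum x_i$ is odd. After $r$
steps, $I=\{i\}$ and $x_i=1$.

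Each outcome is uniform, because exchanging the two halves of $I$ preserves the
distribution conditioned on the earlier outcomes. Hence $H(T)=r$, and $i$ is
uniform. Once a left half has been selected, $Z_I$ lies in the span $C$ of the
measured vectors, for that interval and all later ones. So $Z_{\{i\}}\in C$
unless $i=m$. Since $x_i=1$, the labels $v$ and $v+Z_{\{i\}}$ are equally
probable, and they give the same outcomes. Thus $H(v\mid v+C,T)\ge1-1/m$, and
Eq.~(\ref{eq-meas}) completes the proof. \qed

\medskip
Reading $\langle c,d\rangle$ directly gives an odd block with probability
$2s(m)$. This is the source of the coefficient $2/3$. With a mask, we can raise
the probability to $3s(m)$.

Take $L=4^J$ copies of $\sigma_q$, conditioned on an odd number of $Z$ errors.
Call this mask \emph{good} if it has exactly one error. Index its pairs by
$\ell=(a_1,b_1,\ldots,a_J,b_J)\in\Z^{2J}$, and let $u_\ell$ be their $z$ bits.
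For a function $f:\Z^{2J}\to\Z$, put $[f]=\sum_\ell f(\ell)u_\ell$. This is a
\emph{linear} function of the label for every $f$. For a good mask, it equals
$f(\ell^*)$, where $\ell^*$ is the uniformly distributed position of the error.

A \emph{session} has at most $J$ rounds. Round $j$ takes a fresh block of $m$
Werner pairs with sum $d=(x,z)$ and is executed as follows.
\begin{enumerate}
\item Read $t=x+[a_j]$.
\item Read $y=[(a_j+t)b_j]$. If $y=1$, go to the next round.
\item Read $t'=z+[b_j]$.
\item Read $y'=[(a_j+t+1)(b_j+t'+1)]$. If $y'=1$, go to the next round.
Otherwise stop.
\end{enumerate}

\begin{lemma}\label{lem-session}
Let $s=s(m)$ and $w=1-(1-2s)^J$. A session can be completed with gain $0$ in
such a way that, given a good mask, it uses $w/(2s)$ blocks and produces $3w/2$
independent odd blocks on average.
\end{lemma}
\startproof Suppose first that the mask is good, and write $a,b$ for the
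coordinates $a_j,b_j$ of $\ell^*$. They are uniform and independent of the
earlier rounds. We have $a+t=x$ and $y=xb$. When Step 4 is reached, $b+t'=z$,
so $y'=1$ exactly when $d=0$. The round ends in one of three ways.
\begin{itemize}
\item $y=1$, with probability $s$. Then $(a,b)=(t+1,1)$ is known, and $d$ is
uniform on $\{X,Y\}$.
\item $y'=1$, with probability $1-3s$. Then $(a,b)=(t,t')$ is known, and $d=0$.
\item The session stops, with probability $2s$. Here $xb=0$, $z=b+t'$ and
$d\neq0$. Therefore $d\in\{X,Z\}$ if $t'=0$, and $d\in\{Y,Z\}$ if $t'=1$. In
either case $(a,b)=d+(t,t')$, so the two values of $d$ are equally probable.
\end{itemize}

After the last round, read $[a_i]$ and $[b_i]$ for the unused indices $i$. The
outcomes now confine $\ell^*$ to a set $\Lambda$ of one or two positions, and
they define such a set whether or not the mask is good. Read $u_\ell$ for all
$\ell\notin\Lambda$. These bits all vanish for a good mask. They do not all
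vanish for any other mask, since it has at least three errors. Thus Alice and
Bob learn whether the mask is good. If it is not, they hash everything.

If it is good, its label is either known, or is a function of the two possible
values of the last sum $d$. A function on two points is affine, so
Lemma~\ref{lem-erase} makes the mask perfect. The outcomes depend on the data
blocks only through their sums, and these sums are independent given the
outcomes. Hence every round of the first or third kind leaves an odd block, and
these blocks are independent. The expected number of rounds is
$\sum_{j=0}^{J-1}(1-2s)^j=w/(2s)$, and each round gives an odd block with
probability $3s$. Only readings, rotations and regroupings have been used. \qed

\medskip
The proposed EDP has parameters $J$, $m_0$ and $m$, where $m_0$ and $m$ are
powers of two.
\begin{enumerate}
\item[A.] Divide part of the input into blocks of $m_0$ pairs, and read
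$\sum_ix_i$. If it is $1$, the block is odd. Otherwise read all the $x_i$. If
they all vanish, the pairs are independent copies of $\sigma_q$ with
$q=\eps/(3-2\eps)$.
\item[B.] Collect these copies in groups of $L=4^J$, and read the parity of the
$Z$ errors in each group. The groups with odd parity are masks.
\item[C.] Run one session with each mask, on blocks of $m$ pairs taken from the
rest of the input. The input is divided between A and C so that all of it is
used.
\item[D.] Apply Lemma~\ref{lem-bisect} to all odd blocks from A and C. Hash
everything that remains.
\end{enumerate}

\begin{theorem}\label{th-79}
With suitable parameters, the proposed EDP has $G\ge(7/9-o(1))\eps$ as
$\eps\to0$, and $G\ge0.68\,\eps$ for every $0<\eps\le10^{-4}$. In particular,
\[
D(W_{1-\eps})\ge1-h(\eps)-(\log3-7/9)\,\eps-o(\eps).
\]
\end{theorem}
\startproof Per pair entering A, the numbers of good masks and of other masks
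are
\[
\nu=(1-2\eps/3)^{m_0}\,q(1-q)^{L-1},\qquad
\nu'\le\frac1L\binom L3q^3\le\frac{L^2q^3}6 .
\]
With $s$ and $w$ as in Lemma~\ref{lem-session}, put
\[
\kappa=\Bigl(1-\frac1{m_0}\Bigr)\frac{2s(m_0)}{m_0\eps},\qquad
B=\frac{3w\nu}{2\eps},\qquad \gamma=\frac{3s}{m\eps}.
\]
Per pair entering A, the odd blocks from A gain at least $\kappa\eps$, and
those from C gain at least $(1-1/m)B\eps$. Sessions with good masks use
$m\nu w/(2s)=B/\gamma$ pairs, and the other sessions use at most $mJ\nu'$ pairs.
All remaining steps have gain $0$. Therefore
\begin{equation}\label{eq-main}
\frac G\eps\ge\frac{\kappa+(1-1/m)B}{1+B/\gamma+mJ\nu'} .
\end{equation}

Fix $J$ and $0<\lambda\le1/2$. Choose $m$ with $\lambda/2<m\eps\le\lambda$, and
$m_0$ with $m_0\to\infty$ and $m_0\eps\to0$. As $\eps\to0$, we have
$\kappa\to2/3$, $B=w/2+o(1)$, $1/m\to0$ and $mJ\nu'\to0$. By Eq.~(\ref{eq-s}),
$\gamma\ge1-2\lambda/3$ and $s\ge\lambda/9$, so $w\ge1-(1-2\lambda/9)^J$. Taking
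$\lambda$ small and then $J$ large brings $\gamma$ and $w$ arbitrarily close to
$1$. The right side of Eq.~(\ref{eq-main}) then approaches
\[
\frac{2/3+1/2}{1+1/2}=\frac79 .
\]

For $\eps\le10^{-4}$, take $m_0=128$, $J=5$ and $0.1<m\eps\le0.2$. Then
$\eps/3\le q\le0.3334\eps$ and $Lq\le0.0342$. Eq.~(\ref{eq-s}) and Bernoulli's
inequality give
\[
\kappa\ge0.655,\quad \nu\ge0.319\eps,\quad \gamma\ge0.866,\quad s\ge0.0311,
\quad mJ\nu'\le10^{-4}.
\]
Hence $w\ge0.274$ and $B\ge0.131$. Also $1-1/m\ge0.999$. Thus
\[
\frac G\eps\ge\frac{0.655+0.999B}{1.0001+B/0.866}.
\]
The right side increases with $B$ and exceeds $0.682$ at $B=0.131$. \qed

\subsection{Comparison with known EDPs}

\begin{definition}
An EDP has a \emph{single basis} if, before the final hashing, it only reads,
measures and regroups, and all its checks are linear functions of the $x$ parts
of the input labels. A common rotation of all input pairs is allowed.

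An EDP has \emph{block size} $m$ if it starts from blocks of $m$ pairs, and
applies to each block alone a fixed sequence of rotations and one-bit readings.
It continues until an outcome differs from that of the label $0$, or a pair is
measured, or the label is known. After that it may use any LOCC on all the
blocks.
\end{definition}

The basic protocol of \cite{vv} has a single basis, and so does the protocol of
\cite{hostens} for every choice of its block length. The lookahead protocols
\cite{lookahead} have a fixed block size, since they merge blocks only when a
single pair is left; the search with parameters $(4,4,3)$ reported there has
$m=4$. Any EDP that begins with a recurrence step or a $[[4,2]]$ code, such as
that of \cite{wmu}, has block size $2$ or $4$.

\begin{theorem}\label{th-23}
Let $H_0=h(\eps)+\eps\log3$ and $q=\eps/(3-2\eps)$.
\begin{enumerate}
\item[(a)] An EDP with a single basis has $G\le2\eps/3+H_0\,h(q)$.
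\item[(b)] If $m(H_0+\eps)\le1$, an EDP with block size $m$ has
$G\le\eps\,\bigl(2/3+h(m\eps/2)+m^2\eps\bigr)$.
\end{enumerate}
\end{theorem}
\startproof (a) Let $(x|z)$ be the label of all $n$ input pairs. Given $x$, the
bits $z_i$ are independent of each other and of the outcomes. The entropy of
$z_i$ is $1$ if $x_i=1$, and $h(q)$ if $x_i=0$. The measured vectors span a
space $C$ of vectors of $Z$ type, which we identify with their $z$ parts. Let
$\psi(x,C)$ be the entropy of $z$ given $z+C$, for the given value of $x$.

An outcome has entropy at most $1$. So by Eq.~(\ref{eq-meas}), the gain of a
measurement is at most the expected increase of $\psi$. Thus the total gain is
at most the expectation of $\psi$ at the end. There are $\dim C$ coordinates of
$z$ which, together with $z+C$, determine $z$. Hence
$\psi(x,C)\le\mathrm{wt}(x)+h(q)\dim C$. If a fraction $k$ of the pairs is
measured, this gives $G\le2\eps/3+kh(q)$. The yield is at most $1-k$, so
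$G\le H_0-k$. Therefore either $G\le0$ or $k\le H_0$, and (a) follows.

(b) Suppose that the history of the label $0$ reaches a measurement. Then a
block loses a pair with probability at least $1-m\eps$, and
$G\le H_0+\eps-1/m\le0$.

Otherwise, for $v\ne0$, let $T$ be the index of the first reading whose outcome
differs from that of the label $0$. Let $\rho_T$ be the state of the block given
$T$. The readings have gain $0$, and the later steps yield at most $E_R$. Hence
\begin{equation}\label{eq-er}
mG\le\sum_T\Pr(T)\,\bigl[E_R(\rho_T)-\Phi(\rho_T)\bigr].
\end{equation}

Fix $T$, and let $\alpha$ be the conditional probability that at least two pairs
have errors. The labels with one error that are compatible with $T$ are equally
probable. At most two of them lie at the same position, because a linear
function cannot be $1$ on all of $X,Y,Z$. Call a position \emph{double} if two
do. Given $T$ and exactly one error, let $H_*$ be the entropy of its position,
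and let $\pi$ be the probability that this position is double. Then
\[
\Phi(\rho_T)\ge m-h(\alpha)-(1-\alpha)(H_*+\pi)-2m\alpha .
\]

Choose one compatible error uniformly at each position, or any error where none
is compatible. The state given $T$ and exactly one error is the average, over
these choices, of states of entropy $H_*$ supported on the span of the $m$ chosen
errors. The uniform mixture on such a span is a product of separable pairs, and
the relative entropy to it is $m-H_*$. By convexity,
$E_R(\rho_T)\le(1-\alpha)(m-H_*)+\alpha m$. So the bracket in Eq.~(\ref{eq-er})
is at most $(1-\alpha)\pi+h(\alpha)+2m\alpha$.

A position has only three errors, so it is double for at most one $T$. This gives
$\sum_T\Pr(T)(1-\alpha)\pi\le2m\eps/3$. Also $\sum_T\Pr(T)\le m\eps$ and
$\sum_T\Pr(T)\alpha\le m^2\eps^2/2$. By the concavity of $h$, these two bounds
give $\sum_T\Pr(T)h(\alpha)\le m\eps\,h(m\eps/2)$. Adding the three terms proves
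(b). \qed

\begin{corollary}
EDPs with a single basis or with a fixed block size have $G\le(2/3+o(1))\eps$.
For every $0<\eps\le10^{-4}$, the proposed EDP has a strictly larger yield than
every EDP with a single basis or with block size at most $8$.
\end{corollary}
\startproof The first claim is immediate from Theorem~\ref{th-23}. For
$\eps\le10^{-4}$, the inequality $h(p)\le p\log(e/p)$ shows that the bounds in
(a) and (b) are below $0.676\eps$ and $0.679\eps$ respectively. Compare these
with Theorem~\ref{th-79}. \qed

\section{Conclusion}

We have shown that dephased pairs let a stabilizer based EDP evaluate nonlinear
functions of the error without losing their own distillable entanglement. With
enough of them, the Rains bound of a Bell diagonal pair is approached
arbitrarily closely, and this makes two-way distillable entanglement and two-way
capacity superadditive. For Werner states alone, masks strictly improve the known
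finite protocols at every entangled fidelity below one, and they raise the first
order gain over hashing from $2/3$ to $7/9$.

We have not determined $D(W_F)$. The optimal first order coefficient lies between
$7/9$ and $\log3$, and below fidelity $0.9999$ we have given no numerical value
for the improvement. In our explicit EDP, the limiting factor is the supply of
masks. Finding ways to serve more errors with one mask is a natural next problem.

\end{document}
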